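# Keisler's order is independent of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a decidable supersimple theory of rank one whose equivalence with the random graph in Keisler's order is independent of ZFC. More generally, we give an explicit family of theories which under GCH contains continuum many pairwise incomparable members, and which collapses to the class of the random graph if there are no nowhere dense ultrafilters. It follows that the least unstable class has no absolute characterization provable in ZFC. We also answer a question of Parente: in ZFC, Keisler's order can be computed using arbitrary complete Boolean algebras, with no chain condition and no bound on their size.

## 1. Introduction

All theories are complete and countable. A regular ultrafilter $D$ on an infinite cardinal $\lambda$ *saturates* $T$ if $M^\lambda/D$ is $\lambda^+$-saturated for some, equivalently every, $M\models T$ [1]. We write $T_0\trianglelefteq_\lambda T_1$ if every regular ultrafilter on $\lambda$ that saturates $T_1$ also saturates $T_0$. *Keisler's order* $T_0\trianglelefteq T_1$ means that this holds for all $\lambda$.

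The guiding aim of the subject has been to describe the classes of this order model-theoretically. Shelah [9, Chapter VI] showed that the two lowest classes are the stable theories without and with the finite cover property. Malliaris [2] showed that the theory $T_{\rm rg}$ of the random graph is least among the unstable theories. Malliaris and Shelah showed that:

- $SOP_2$ theories are maximal [4];
- simplicity is a dividing line, assuming a supercompact cardinal [5];
- in ZFC the order has infinitely many classes [6], and indeed embeds $\mathcal P(\omega)/\mathrm{fin}$ [7].

Parente [8] and Ulrich [11] reformulated $\trianglelefteq_\lambda$ in terms of complete Boolean algebras with the $\lambda^+$-chain condition.

Some results in this area use extra axioms. To my knowledge, however, no instance of $T_0\trianglelefteq T_1$ was known to depend on the model of set theory. We show that this happens already at the first unstable class.

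Let $\mathfrak c=2^{\aleph_0}$, and consider the following hypothesis.

> **(H)** $\mathfrak c$ is regular, the reals are not a union of fewer than $\mathfrak c$ null sets, and $2^{\mathfrak c}=\mathfrak c^+$.

It follows from GCH, and also from Martin's axiom together with $2^{\mathfrak c}=\mathfrak c^+$.

**Theorem A.** *For each infinite $A\subseteq\omega$ there is an unstable supersimple theory $T_A$ of SU-rank $1$, uniformly computable from $A$, such that:*

1. *If there is no nowhere dense ultrafilter, then every $T_A$ is Keisler-equivalent to $T_{\rm rg}$.*
2. *If (H) holds, then every $T_A$ is strictly above $T_{\rm rg}$, and $T_A\trianglelefteq T_B$ if and only if $B\setminus A$ is finite. All the separations occur at $\lambda=\mathfrak c$.*
3. *In ZFC, $T_A\trianglelefteq_\lambda T_{\rm rg}$ for every $\lambda$ below the pseudo-intersection number $\mathfrak p$.*

**Corollary B.** *Assume ZFC is consistent.*

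1. *The statement $T_\omega\trianglelefteq T_{\rm rg}$, which concerns two decidable theories, is independent of ZFC.*
2. *There is no parameter-free $\Sigma^1_2$ or $\Pi^1_2$ property of theories which ZFC proves to characterize the Keisler class of $T_{\rm rg}$.*

*Proof.* Take a model with no nowhere dense ultrafilter (Fact 2 below). There $T_\omega$ is equivalent to $T_{\rm rg}$. In its constructible universe GCH holds, so the two theories are not equivalent. By Shoenfield's absoluteness theorem, $T_\omega$ has the same $\Sigma^1_2$ and $\Pi^1_2$ properties in both models. ∎

Stability, the finite cover property, simplicity, lowness and $SOP_n$ are all arithmetical properties of a theory. So the least unstable class cannot be characterized in the way the two stable classes were.

Parente [8, Question 3.10] asked whether the chain condition can be removed from his characterization. Our second theorem removes both that condition and his bound on the size of the algebra. Morality, the Boolean-algebraic form of saturation, is recalled in Section 6.

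**Theorem C (ZFC).** *Let $\kappa$ be infinite, and let $U$ be any ultrafilter on any complete Boolean algebra $\mathbb B$. There is a regular ultrafilter on $\kappa$ that saturates exactly those $T$ for which $U$ is $(\kappa,\mathbb B,T)$-moral.*

**Method.** The separations in [6, 7] use chain conditions, which prevent every suitable ultrafilter on a given algebra from saturating a theory. We instead design $T_A$ so that, once the random graph is saturated, realizing its types depends only on arbitrarily small nonstandard integers. Each such integer induces an ultrafilter on $\omega$. If none of these is nowhere dense, the types are realized. Under (H) we control all these integers at once, by building an ultrafilter on a measure algebra that commutes with certain infinite sums.

### Results used

A nonprincipal ultrafilter $V$ on $\omega$ is *nowhere dense* if for every $f:\omega\to\mathbb Q$ there is $S\in V$ with $f[S]$ nowhere dense.

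A map $f$ from $[\lambda]^{<\omega}$ to a Boolean algebra is *monotone* if it reverses inclusion, and *multiplicative* if $f(S\cup S')=f(S)\wedge f(S')$. A filter is *$\lambda^+$-good* if every monotone map from $[\lambda]^{<\omega}$ into it has a multiplicative refinement, that is, a pointwise smaller multiplicative map into the filter.

**Fact 1** (Malliaris [2]). $T_{\rm rg}\trianglelefteq T$ for every unstable $T$.

**Fact 2** (Shelah [10]). If ZFC is consistent, so is ZFC together with "there is no nowhere dense ultrafilter".

**Fact 3** (Malliaris–Shelah [3]; see [8, Theorems 3.4 and 3.5]). Let $\mathbb B$ be a complete $\lambda^+$-c.c. Boolean algebra of size at most $2^\lambda$. There is a surjective homomorphism $\pi:\mathcal P(\lambda)\to\mathbb B$ such that $\pi^{-1}(1)$ is a regular $\lambda^+$-good filter. For any ultrafilter $U$ on $\mathbb B$, the regular ultrafilter $\pi^{-1}[U]$ saturates $T$ if and only if $U$ is $(\lambda,\mathbb B,T)$-moral.

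## 2. The theories

Define finite sets $W_j$, for $j<\omega$, recursively by
$$
d_j=1+\sum_{i<j}|W_i|,\qquad M_j=(2^{j+1}d_j)^{d_j},\qquad n_j=M_j^{\,j},\qquad W_j=\{1,\dots,2^{j+1}d_jn_j\}^{n_j}.
$$
These sets are pairwise disjoint. We call $j$ the *level* of the elements of $W_j$, and put $W_A=\bigcup_{j\in A}W_j$ for infinite $A\subseteq\omega$.

For $\sigma,\rho\in W_j$, write $\sigma\sim\rho$ if the two sequences agree in at least one place. The following properties are immediate.

- **(W1)** Any $n_j$ elements of $W_j$ have a common $\sim$-neighbour, and $n_j>j$.
- **(W2)** The neighbours of any $\sigma\in W_j$ make up a proportion at most $2^{-j-1}/d_j$ of $W_j$.
- **(W3)** A cube $[0,1]^d$ with $d<d_j$ can be split into at most $M_j$ pieces of $\ell^1$-diameter at most $2^{-j}$.

Add a blank symbol $*$, which is $\sim$-related to nothing. For infinite $A\subseteq\omega$, let
$$
P=\prod_{j<\omega}W_j,\qquad P_A=\prod_{j\in A}(W_j\cup\{*\})\times\prod_{j\notin A}\{*\}.
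$$
Both are Cantor spaces. Let $Q$ consist of the elements of $P$ and their finite initial segments. Call $g\in P_A$ and $\tau\in Q$ *compatible* if
$$
\tau\text{ is infinite,}\quad\text{or}\quad g(j)\sim\tau(j)\text{ for some }j<|\tau|.
$$

A *labelled graph* is a bipartite graph with sides $X,Y$ in which vertices of $X$ have labels in $P_A$, vertices of $Y$ have labels in $Q$, and adjacent vertices have compatible labels.

The language has the edge relation and unary predicates $X_s,Y_t$, saying that the label extends the finite sequence $s$ or $t$. Having a given finite label is quantifier-free definable, since the $W_j$ are finite. The labelled graphs form a universally axiomatized class with free amalgamation. We take its generic theory, in the style of the theories of [7].

Given a finite labelled graph $F$ and a set $F^+$ of vertices on one side, a *request* asks for a new vertex on the other side whose neighbours in $F$ are exactly $F^+$. It also makes one of three demands on that vertex:

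- (a) it lies in $Y_t$;
- (b) it lies in $Y$ and has label exactly $t$;
- (c) it lies in $X_s$.

The request is *feasible* if it is met in some labelled graph extending $F$.

**Lemma 2.1.** *Feasibility of a request is expressed by a quantifier-free formula in the vertices of $F$, computable from the request and $A$.*

*Proof.* A request of type (a) is always feasible, using an infinite label. For type (b), feasibility depends only on the first $|t|$ entries of the labels in $F^+$.

For type (c), let $n=|F^+|$. Choose $|s|=L_0<\dots<L_{n+1}$ so that each interval $[L_i,L_{i+1})$ contains some $j_i\in A$ with $j_i\ge n$. We claim that the request is feasible as soon as some $g\supseteq s$ is compatible with those labels in $F^+$ that have length at most $L_n$. This condition is clearly necessary, and it involves only finitely many predicates.

Choose $i\le n$ such that no label in $F^+$ has length in $(L_i,L_{i+1}]$. By (W1), we can change $g(j_i)$ to a common neighbour of the $\tau(j_i)$, as $\tau$ ranges over the labels in $F^+$ of length greater than $L_{i+1}$. Compatibility with labels of length at most $L_i$ is unaffected. ∎

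Let $T_A$ say that the structure is a labelled graph in which every feasible request over a finite subgraph is met.

**Lemma 2.2.** *$T_A$ is consistent and complete, and it eliminates quantifiers. It is unstable and supersimple of SU-rank $1$.*

*Proof.* Free amalgamation and unions of chains give a model. In an $\aleph_0$-saturated model, every one-vertex extension of a finite labelled subgraph is realized, because each finite part of its quantifier-free type follows from a feasible request. Back-and-forth gives completeness and quantifier elimination.

Vertices of $Y$ with infinite labels witness the independence property.

Let $p(x,\bar a)$ be a complete nonalgebraic $1$-type, where $\bar a$ has distinct entries. Let $(\bar a_i)$ be an indiscernible sequence starting with $\bar a$. Entries in the same position have the same label, and entries in different positions are distinct. So $\bigcup_i p(x,\bar a_i)$ describes a one-vertex extension of labelled graphs, and is consistent. Thus only algebraic $1$-types divide. ∎

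Being complete and axiomatized computably in $A$, the theory $T_A$ is computable from $A$.

## 3. A saturation criterion, and the collapse

Fix a regular ultrafilter $D$ on $\lambda$. An *internal* object is an element of the corresponding ultrapower by $D$. Standard objects are identified with their diagonal images. Consider the following property of $D$.

> **$(G_A)$** For every $Z\subseteq P$ with $|Z|\le\lambda$ and every nonstandard integer $K$, there is $g\in(P_A)^\lambda/D$ such that each $z\in Z$ satisfies $g(j)\sim z(j)$ for some nonstandard $j<K$.

**Proposition 3.1.** *$D$ saturates $T_A$ if and only if it saturates $T_{\rm rg}$ and satisfies $(G_A)$.*

*Proof.* Fix an $\aleph_0$-saturated $M\models T_A$, and put $N=M^\lambda/D$. Each $a\in N$ has an *internal label* $\hat a$, represented by the labels of the $a(i)$. Its actual label in $N$ is the restriction of $\hat a$ to standard coordinates.

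Suppose $D$ saturates $T_A$. Then it saturates $T_{\rm rg}$ by Fact 1. Given $Z$ and $K$, choose $a_z\in Y^N$ with internal label $z{\restriction}K$. The actual label of $a_z$ is infinite. By saturation, some vertex with label $(*,*,\dots)$ is adjacent to every $a_z$. Its internal label $g$ is compatible with each $z{\restriction}K$, and is blank at standard coordinates. So $g$ witnesses $(G_A)$.

Conversely, suppose $D$ saturates $T_{\rm rg}$ and satisfies $(G_A)$. We use two standard consequences of the first assumption.

- **(S)** Two disjoint subsets of an ultrapower by $D$, each of size at most $\lambda$, are separated by an internal set. To see this, place the base set inside a model of $T_{\rm rg}$ and realize the separating type.
- **(L)** Any $\lambda$ nonstandard integers have a nonstandard lower bound. To see this, take an internal set that contains $\omega$ and omits them all, and take the least integer outside it.

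Let $p$ be a complete nonalgebraic $1$-type over $F\subseteq N$, where $|F|\le\lambda$. It prescribes a side, a label $g_0$, and a set $F^+\subseteq F$ of neighbours. We first find an internal label $\hat g$ that restricts to $g_0$ and is internally compatible with $\hat a$ for every $a\in F^+$.

If the side is $Y$, the constant label $g_0$ works. Either it is infinite, or compatibility with it involves only standard coordinates.

Suppose the side is $X$. Any $\hat g$ restricting to $g_0$ handles those $a\in F^+$ whose actual label is finite. If $a\in F^+$ has infinite actual label $z_a$, overspill gives a nonstandard $K_a$ with $z_a{\restriction}K_a\subseteq\hat a$. By (L), choose a nonstandard $K$ below all the $K_a$. By $(G_A)$, choose an internal $g$ and nonstandard $j_a<K$ with
$$g(j_a)\sim z_a(j_a)=\hat a(j_a).$$
By (L) again, choose a nonstandard $K'$ below all the $j_a$. Let $\hat g$ agree with $g_0$ below $K'$ and with $g$ from $K'$ on. This label is as required.

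By (S), choose an internal set $(S_i)_{i<\lambda}$ that contains $F^+$ and omits $F\setminus F^+$. By regularity, choose finite sets $F_i\subseteq M$ such that each $a\in F$ has $a(i)\in F_i$ for $D$-almost all $i$. Choose $b(i)\in M\setminus F_i$ on the prescribed side, with label $\hat g(i)$, whose neighbours in $F_i$ are exactly the vertices of $S_i\cap F_i$ on the opposite side with compatible labels. By Łoś's theorem and quantifier elimination, $b$ realizes $p$. ∎

If $B\setminus A$ is finite, then $(G_B)$ implies $(G_A)$: make the finitely many coordinates in $B\setminus A$ blank. So ZFC proves
$$B\setminus A\text{ finite}\ \Longrightarrow\ T_A\trianglelefteq T_B.\tag{1}$$

**Proof of Theorem A(1).** By Fact 1 and Proposition 3.1, it suffices to show that every $D$ satisfies $(G_A)$.

Given a nonstandard $K$, let $V=\{S\subseteq\omega:K^{-1}[S]\in D\}$. This ultrafilter is nonprincipal, and by hypothesis it is not nowhere dense. Since $\mathbb Q$ is homeomorphic to a dense subset of $P_A$, there is $f:\omega\to P_A$ such that $f[S]$ is somewhere dense for all $S\in V$. Put $g=f(K)$.

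For $z\in P$ and $L<\omega$, let
$$
\begin{aligned}
S&=\{k: f(k)(j)\not\sim z(j)\text{ whenever }L\le j<k\},\\
E&=\{h\in P_A:h(j)\not\sim z(j)\text{ for all }j\ge L\}.
\end{aligned}
$$
The set $E$ is closed and nowhere dense, because $A$ is infinite. The closure of $f[S]$ is contained in $f[S]\cup E$. It is therefore meagre, and hence nowhere dense. Thus $S\notin V$.

So for every standard $L$ there is $j\in[L,K)$ with $g(j)\sim z(j)$. The largest $j<K$ with $g(j)\sim z(j)$ is therefore nonstandard. ∎

**Proof of Theorem A(3).** For $z\in P$, put
$$O_z=\bigcup_{j<\omega}\{\sigma\in W_j:\sigma\sim z(j)\}.$$
By (W1), any finitely many of the sets $O_z\cap W_A$ have infinite intersection. If $|Z|<\mathfrak p$, choose an infinite $S\subseteq W_A$ that is almost contained in $O_z$ for every $z\in Z$.

Given a nonstandard $K$, take an internal element $\sigma$ of $S$ whose level $j$ is as large as possible below $K$. Then $j$ is nonstandard, so $\sigma\sim z(j)$ for all $z\in Z$. The internal sequence with $\sigma$ at $j$ and blanks elsewhere witnesses $(G_A)$. ∎

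## 4. Tame ultrafilters on probability algebras

In this section and the next, assume (H) and fix an infinite $A\subseteq\omega$.

Give $P$ the product of the uniform measures. Enumerate its Borel null sets in order type $\mathfrak c$, and at each step choose a new point outside those listed so far. This gives a set $Z\subseteq P$ of size $\mathfrak c$ that meets each null set in fewer than $\mathfrak c$ points.

We say **for most $z$** to mean "for all but fewer than $\mathfrak c$ elements $z\in Z$". This quantifier commutes with countable conjunctions. Anything true almost everywhere in $P$ is true for most $z$.

A *probability algebra* is the measure algebra of a probability space. Its subalgebras will always be $\sigma$-subalgebras. For an ultrafilter $U$ on a probability algebra and a random variable $f$ with values in $[0,\infty]$, put
$$U(f)=\inf\{r:[f\le r]\in U\}\in[0,\infty].$$
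This is the limit of $f$ along $U$. It is monotone, additive and positively homogeneous.

A *weight* is a family $w=(w(\sigma):\sigma\in W_A)$ of nonnegative random variables such that $\sum_{\sigma\in W_j}w(\sigma)\le1$ for each $j\in A$. For $z\in P$, finite $s\subseteq P$ and $L\ge1$, put
$$
w_j[z]=\sum_{\substack{\sigma\in W_j\\ \sigma\sim z(j)}}w(\sigma),\qquad
w[z]=\sum_{j\in A}w_j[z],\qquad
w[s]=\sum_{z\in s}w[z],\qquad
|w|_L=\sum_{\substack{j\in A\\ j<L}}\ \sum_{\sigma\in W_j}w(\sigma).
$$
For $j\notin A$ we set $w_j[z]=0$. Applying $U$ to each entry of $w$ gives a constant weight $U(w)$.

**Definition.** An ultrafilter $U$ is *tame* if for every weight $w$,
$$U(w[z])=U(w)[z]\quad\text{for most }z.$$
The inequality $\ge$ always holds.

An element is *positive* for a filter if it meets every member of the filter.

**Definition.** A proper filter $\mathcal F$ is *admissible* if it has the following property. Suppose that $b$ is an element, that $w$ is a weight, and that
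$$b_L:=b\wedge[\,|w|_L\le1/L\,]$$
is positive for every $L\ge1$. Then there is $Z_0\subseteq Z$, of size less than $\mathfrak c$, such that $b\wedge[w[s]\le\varepsilon]$ is positive for all finite $s\subseteq Z\setminus Z_0$ and all $\varepsilon>0$.

**Lemma 4.1.** *If $u$ is a constant weight, then $u[z]<\infty$ for most $z$. If $u^L$ are constant weights with $|u^L|_L\le1/L$, then $u^L[z]\to0$ as $L\to\infty$, for most $z$.*

*Proof.* By (W2), $\int u_j[z]\,dz\le2^{-j}$. This proves the first statement. For the second,
$$
u^L[z]\le\frac1L+\sum_{j\ge L}u^L_j[z]
\qquad\text{and}\qquad
\int\sum_L\sum_{j\ge L}u^L_j[z]\,dz<\infty.\qquad∎
$$

**Lemma 4.2.** *On a probability algebra $\mathbb B$ of size at most $\mathfrak c$, every admissible filter $\mathcal F$ extends to a tame ultrafilter.*

*Proof.* There are at most $\mathfrak c$ weights. Take a continuous increasing chain $(N_\delta:\delta<\mathfrak c)$ of elementary submodels of a large $H(\theta)$ such that:

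- $|N_\delta|<\mathfrak c$ and $N_\delta\cap\mathfrak c\in\mathfrak c$;
- $A,Z,\mathbb B,\mathcal F\in N_0$;
- the union contains all elements of $\mathbb B$, all elements of $Z$, and all weights.

Any member of $N_\delta$ of size less than $\mathfrak c$ is then a subset of $N_\delta$.

We build increasing ultrafilters $U_\delta$ on the Boolean algebras $\mathbb B\cap N_\delta$, consisting of $\mathcal F$-positive elements. Start with the restriction of any ultrafilter extending $\mathcal F$, and take unions at limits.

Given $U_\delta$, call a weight $w\in N_\delta$ *null* if $[\,|w|_L\le1/L\,]\in U_\delta$ for all $L$. Consider the elements
$$
[w[z]\le1/n]\qquad\bigl(w\in N_\delta\text{ null},\ z\in Z\cap(N_{\delta+1}\setminus N_\delta),\ n\ge1\bigr).\tag{2}
$$
We claim that these, together with $\mathcal F\cup U_\delta$, have the finite intersection property.

Take $b\in U_\delta$, null weights $w^1,\dots,w^r\in N_\delta$, and a finite $s\subseteq Z\setminus N_\delta$. The average $w$ of the $w^i$ is null, so admissibility applies to $b$ and $w$. By elementarity its exceptional set $Z_0$ can be chosen in $N_\delta$, and then $Z_0\subseteq N_\delta$. Hence $b\wedge[w[s]\le1/(rn)]$ is positive, which proves the claim.

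Extend the whole family to an ultrafilter on $\mathbb B$, and let $U_{\delta+1}$ be its restriction to $N_{\delta+1}$. It contains the elements (2).

The union $U=\bigcup_\delta U_\delta$ is an ultrafilter extending $\mathcal F$. Given a weight $w$, let $u=U(w)$, and let $w'=\max(w-u,0)$ entrywise. Choose $\delta$ with $w'\in N_\delta$. Since $U(w')=0$, the weight $w'$ is null at stage $\delta$ and at all later stages. By continuity of the chain and (2), $U(w'[z])=0$ for all $z\in Z\setminus N_\delta$. As $w[z]\le u[z]+w'[z]$, the ultrafilter $U$ is tame. ∎

**Lemma 4.3.** *If $\mathbb B\subseteq\mathbb B'$ are probability algebras and $U$ is tame on $\mathbb B$, then $U$ generates an admissible filter on $\mathbb B'$. Also, a countable increasing union of admissible filters is admissible.*

*Proof.* For the second statement, an element is positive for the union exactly when it is positive for each filter. So we can take the union of the exceptional sets.

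For the first, let $b,w$ be as in the definition of admissibility. Put $p_L=\mathbb E(1_{b_L}\mid\mathbb B)$. Since $b_L$ is positive, $[p_L>0]\in U$. Define a weight over $\mathbb B$ by
$$v^L=\mathbb E(w1_{b_L}\mid\mathbb B)/p_L$$
on $[p_L>0]$, and by $0$ elsewhere. Then $|v^L|_L\le1/L$. By tameness and Lemma 4.1, for most $z$ we have
$$U(v^L[z])=U(v^L)[z]\longrightarrow0.$$

Let $s$ be a finite set of such $z$, and let $\varepsilon>0$. Choose $L$ with $[v^L[s]<\varepsilon]\in U$. For any $a\in U$, the element $a'=a\wedge[p_L>0]\wedge[v^L[s]<\varepsilon]$ is nonzero, and
$$
\int_{a'\wedge b_L}w[s]=\int_{a'}v^L[s]\,p_L<\varepsilon\int_{a'}p_L=\varepsilon\Pr(a'\wedge b_L).
$$
Hence $a\wedge b\wedge[w[s]\le\varepsilon]\ne0$. ∎

The next lemma realizes a type of the random graph while preserving tameness. A *$\mathbb B$-valued equivalence relation* is a family $(e_{\alpha\beta})$ in $\mathbb B$ with $e_{\alpha\alpha}=1$, $e_{\alpha\beta}=e_{\beta\alpha}$ and $e_{\alpha\beta}\wedge e_{\beta\gamma}\le e_{\alpha\gamma}$.

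**Lemma 4.4.** *Let $U$ be tame on $\mathbb B$, and obtain $\mathbb B'$ by adjoining $\mathfrak c$ independent fair coins, independent of $\mathbb B$. Let $(e_{\alpha\beta})_{\alpha,\beta<\mathfrak c}$ be a $\mathbb B$-valued equivalence relation with $e_{\alpha\beta}\notin U$ for $\alpha\ne\beta$, and let $\eta:\mathfrak c\to2$. Then there is an admissible filter on $\mathbb B'$ that contains $U$ and contains elements $x_\alpha$ $(\alpha<\mathfrak c)$ satisfying*
$$x_\alpha\wedge x_\beta\wedge e_{\alpha\beta}=0\quad\text{whenever }\eta(\alpha)\ne\eta(\beta).\tag{3}$$

*Proof.* **The filter.** The element $m_{\alpha\gamma}=e_{\alpha\gamma}\wedge\neg\bigvee_{\gamma'<\gamma}e_{\alpha\gamma'}$ says that $\gamma$ is the least member of the class of $\alpha$. For fixed $\alpha$ these elements form a partition of unity, with countably many nonzero pieces. Put
$$x_\alpha=\bigvee_\gamma\bigl(m_{\alpha\gamma}\wedge[\text{coin }\gamma\text{ shows }\eta(\alpha)]\bigr).$$
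Then (3) holds. For finite $t\subseteq\mathfrak c$, write $x_t=\bigwedge_{\alpha\in t}x_\alpha$.

Define a finitely additive probability measure on $\mathbb B'$ by
$$\mu(a)=U\bigl(\mathbb E(1_a\mid\mathbb B)\bigr).$$
For finite $t$, the event that the members of $t$ lie in distinct classes belongs to $U$. On that event they use distinct coins. So under $\mu$ the $x_\alpha$ are independent, each with probability $1/2$.

Let $\mathcal F$ be generated by the $x_\alpha$ and the elements of $\mu$-measure $1$. It is proper and contains $U$. An element $a$ is positive exactly when $\mu(a\wedge x_t)>0$ for all finite $t$.

Regard $\mu$ as a Radon measure on the Stone space of $\mathbb B'$, and identify elements of $\mathbb B'$ with clopen sets. A random variable $f\ge0$ gives a continuous function $\hat f(q)=q(f)$ on this space. We have
$$\int\hat f\,d\mu\le U\bigl(\mathbb E(f\mid\mathbb B)\bigr),\tag{4}$$
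with equality for bounded $f$. The bounded case follows by uniform approximation with simple functions. The general case follows by truncation and monotone convergence.

Now let $b,w$ be as in the definition of admissibility. Write $\hat w$ for the weight on the Stone space whose entries are $\widehat{w(\sigma)}$.

**Step 1: for most $z$, $\widehat{w[z]}=\hat w[z]$ holds $\mu$-almost everywhere.** The inequality $\ge$ holds everywhere. Put $v=\mathbb E(w\mid\mathbb B)$. By (4), tameness and Lemma 4.1, for most $z$,
$$
\int\widehat{w[z]}\,d\mu\le U(v[z])=U(v)[z]=\int\hat w[z]\,d\mu<\infty.
$$
This proves the assertion.

**Step 2: only countably many $x_\alpha$ matter.** Let $\Sigma$ be the $\sigma$-algebra on the Stone space generated by $b$ and the entries of $\hat w$. The space $L^2(\Sigma,\mu)$ is separable, and the functions
$$\chi_r=\prod_{\alpha\in r}(2\cdot1_{x_\alpha}-1)\qquad(r\subseteq\mathfrak c\text{ finite})$$
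are orthonormal in $L^2(\mu)$. By Bessel's inequality, all but countably many $\chi_r$ are orthogonal to $L^2(\Sigma,\mu)$. Let $J$ be the union of the exceptional sets $r$; it is countable. Since $1_{x_t}=2^{-|t|}\sum_{r\subseteq t}\chi_r$, we obtain
$$\mu(S\cap x_t)=2^{-|t\setminus J|}\mu(S\cap x_{t\cap J})\qquad(S\in\Sigma).\tag{5}$$

**Step 3: admissibility.** For finite $t\subseteq J$ and $L\ge1$, we have $\mu(b_L\wedge x_t)>0$. Let $u^{t,L}$ be the $\mu$-average of $\hat w$ over $b_L\wedge x_t$. It is a constant weight with $|u^{t,L}|_L\le1/L$. By Lemma 4.1, most $z$ satisfy both the conclusion of Step 1 and
$$u^{t,L}[z]\to0\quad\text{for every finite }t\subseteq J.$$

Let $s$ be a finite set of such $z$, let $\varepsilon>0$, and put $S=b\cap\{\hat w[s]<\varepsilon\}\in\Sigma$. For finite $t\subseteq J$, choose $L$ with $u^{t,L}[s]<\varepsilon$. This shows $\mu(S\cap x_t)>0$. By (5), the same holds for every finite $t\subseteq\mathfrak c$.

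By Step 1, $S$ is contained in $b\wedge[w[s]\le\varepsilon]$ up to a $\mu$-null set. So that element is positive. ∎

The last lemma will produce $(G_C)$ for a set $C$ disjoint from $A$. Tameness still refers to $A$. We regard $\mathcal P(W_C)$ as an atomic probability algebra, and use the sets $O_z$ from Section 3.

**Lemma 4.5.** *If $C\subseteq\omega\setminus A$ is infinite, there is a nonprincipal tame ultrafilter $V$ on $W_C$ containing $O_z\cap W_C$ for every $z\in P$.*

*Proof.* For $S\subseteq W_C$ and $j\in C$, let $\nu_j(S)$ be the least size of a subset of $W_j$ that has no common neighbour in $S\cap W_j$. This is well defined by (W2). The function $\nu_j$ is monotone and subadditive.

Call $S$ *small* if there is $k$ such that $\nu_j(S)\le M_j^k$ for all $j\in C$. The small sets form an ideal containing the finite sets. The ideal is proper, because $\nu_j(W_C)>M_j^{\,j}$ by (W1). Each $W_C\setminus O_z$ is small, because $\nu_j(W_C\setminus O_z)\le1$. By Lemma 4.2, it suffices to show that the dual filter is admissible.

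Here a weight is a family of constant weights $(w^\rho:\rho\in W_C)$. Suppose that no $b_L$ is small. For each $L$, choose $j=j_L\ge L$ in $C$ with $\nu_j(b_L)>M_j^{L+1}$. By (W3) and subadditivity, there is $S_L\subseteq b_L\cap W_j$ such that:

- $\nu_j(S_L)>M_j^L$;
- the restrictions of the $w^\rho$, for $\rho\in S_L$, to levels below $j$ lie within $\ell^1$-distance $2^{-j}$ of one another.

Let $u^L$ be one of these weights $w^\rho$. Then $|u^L|_L\le1/L$.

For $j\in C$, put $H_j(z)=\sum_{\rho\in W_j}\sum_{i>j}w^\rho_i[z]$. By (W2),
$$
\int\sum_{j\in C}H_j(z)\,dz\le\sum_i\frac{2^{-i}}{d_i}\sum_{j<i}|W_j|<\infty.
$$
So $H_j(z)\to0$ for most $z$.

Weights have no entries at level $j_L$, because $j_L\notin A$. Therefore
$$w^\rho[z]\le u^L[z]+2^{-j_L}+H_{j_L}(z)\qquad(\rho\in S_L).$$
By Lemma 4.1, the right side tends to $0$ for most $z$. For a finite set $s$ of such $z$ and $\varepsilon>0$, the set $b\cap[w[s]\le\varepsilon]$ contains $S_L$ for all large $L$. Hence it is not small. ∎

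## 5. Separating the theories

**Proposition 5.1.** *Assume (H). Let $C\subseteq\omega\setminus A$ be empty or infinite. There is a regular ultrafilter $D$ on $\mathfrak c$ that saturates $T_{\rm rg}$, fails $(G_A)$, and satisfies $(G_C)$ if $C$ is infinite.*

*Proof.* **The construction.** Let $\mathbb B$ be the measure algebra of $2^{\mathfrak c^+\times\mathfrak c}$, and let $\mathbb B_\xi$ be the subalgebra on the coordinates $\xi\times\mathfrak c$. Every element depends on countably many coordinates. So $|\mathbb B_\xi|\le\mathfrak c$ for $\xi<\mathfrak c^+$, and $|\mathbb B|=2^{\mathfrak c}$.

Since $2^{\mathfrak c}=\mathfrak c^+$, we can list all pairs $(e,\eta)$ along the even ordinals below $\mathfrak c^+$, each cofinally often. Here $e$ is a $\mathbb B$-valued equivalence relation on $\mathfrak c$, and $\eta:\mathfrak c\to2$.

We construct increasing tame ultrafilters $U_\xi$ on $\mathbb B_\xi$. The ultrafilter on $\mathbb B_0=\{0,1\}$ is tame.

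*Limits.* At uncountable cofinality, take the union. It is tame because every weight belongs to an earlier stage. At countable cofinality, the earlier ultrafilters generate an admissible filter by Lemma 4.3, and we apply Lemma 4.2.

*Even $\xi$.* If the listed pair satisfies the hypotheses of Lemma 4.4 over $(\mathbb B_\xi,U_\xi)$, apply that lemma and then Lemma 4.2 to obtain $U_{\xi+1}$.

*Odd $\xi$, when $C$ is infinite.* Use the new coins to choose a partition of unity $(c^\xi_\rho:\rho\in W_C)$ into nonzero elements, independent of $\mathbb B_\xi$. The algebra generated by $\mathbb B_\xi$ and this partition consists of the elements $\bigvee_\rho(c^\xi_\rho\wedge a_\rho)$, with uniquely determined $a_\rho\in\mathbb B_\xi$. With $V$ from Lemma 4.5, define an ultrafilter $U'$ on it by
$$
\bigvee_\rho(c^\xi_\rho\wedge a_\rho)\in U'\iff\{\rho:a_\rho\in U_\xi\}\in V.\tag{6}
$$
A weight on this algebra is a countable family $(w^\rho)$ of weights over $\mathbb B_\xi$. Tameness of $U_\xi$ and of $V$ gives, for most $z$,
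$$
U'(w[z])=\lim_{\rho\to V}U_\xi(w^\rho[z])=\lim_{\rho\to V}U_\xi(w^\rho)[z]=U'(w)[z].
$$
So $U'$ is tame. Extend it to a tame $U_{\xi+1}$ by Lemmas 4.3 and 4.2.

At all remaining successor steps, extend $U_\xi$ by those same two lemmas.

The union $U=\bigcup_\xi U_\xi$ is a tame ultrafilter on $\mathbb B$. Take $\pi:\mathcal P(\mathfrak c)\to\mathbb B$ from Fact 3, and put $D=\pi^{-1}[U]$.

Any countable partition of unity $(a_k)$ in $\mathbb B$ *lifts* to a function $f$ on $\mathfrak c$ with $\pi[f=k]=a_k$. Indeed, choose preimages, make them disjoint, and add the remainder, whose image is $0$, to one piece. Then $\pi[f\in S]=\bigvee_{k\in S}a_k$ for every $S$, since $\ge$ holds both for $S$ and for its complement.

**$D$ saturates $T_{\rm rg}$.** It suffices to realize a nonalgebraic type over $\mathfrak c$ distinct elements $y_\alpha$ of an ultrapower, with adjacencies prescribed by some $\eta:\mathfrak c\to2$. Put $e_{\alpha\beta}=\pi[y_\alpha=y_\beta]$. The construction provides $x_\alpha\in U$ satisfying (3). Choose sets $I_\alpha\subseteq\mathfrak c$ with $\pi(I_\alpha)=x_\alpha$. The monotone map
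$$
t\longmapsto\mathfrak c\setminus\bigcup\{I_\alpha\cap I_\beta\cap[y_\alpha=y_\beta]:\alpha,\beta\in t,\ \eta(\alpha)\ne\eta(\beta)\}
$$
takes values in the good filter $\pi^{-1}(1)$. Let $f$ be a multiplicative refinement in that filter.

Intersect each $I_\alpha\cap f(\{\alpha\})$ with the $\alpha$th member of a regularizing family, obtaining $I'_\alpha\in D$. Each $i$ lies in only finitely many $I'_\alpha$. Among these indices, different values of $\eta(\alpha)$ belong to different vertices $y_\alpha(i)$. So at each $i$ we can choose a new vertex with the prescribed adjacencies. These vertices realize the type.

**$D$ satisfies $(G_C)$ if $C$ is infinite.** Let $K$ be nonstandard. Choose an odd $\xi$ such that $\pi[K>j]\in U_\xi$ for all $j<\omega$. Lift $(c^\xi_\rho)$ to $f:\mathfrak c\to W_C$, and let $\ell(i)$ be the level of $f(i)$.

By (6), the image of $D$ under $f$ is $V$. Hence $\ell$ is nonstandard, and $f\sim z(\ell)$ modulo $D$ for every $z\in P$. Again by (6),
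$$
\pi[\ell<K]\ge\bigvee_\rho\bigl(c^\xi_\rho\wedge\pi[K>\mathrm{level}(\rho)]\bigr)\in U.
$$
So the internal sequence with $f$ at $\ell$ and blanks elsewhere witnesses $(G_C)$.

**$D$ fails $(G_A)$.** Since $\mathbb B$ is atomless, $U$ contains a decreasing sequence of elements whose measures tend to $0$. So there is a partition of unity $(k_n)_{n<\omega}$ with no piece in $U$. Lift it to $K:\mathfrak c\to\omega$, which is nonstandard.

Suppose that $g:\mathfrak c\to P_A$ witnesses $(G_A)$ for this $K$ and the set $Z$ of Section 4. Define a weight by
$$w(\sigma)=1_{\pi[g(j)=\sigma]}\qquad(j\in A,\ \sigma\in W_j).$$
By tameness and Lemma 4.1, some $z\in Z$ satisfies $U(w[z])=U(w)[z]<\infty$. Subtracting a sufficiently long finite part of the sum, we find $L$ with
$$U\Bigl(\sum_{j\ge L}w_j[z]\Bigr)<1.\tag{7}$$

By the choice of $g$, the set
$$S=\{i:g(i)(j)\sim z(j)\text{ for some }j\in[L,K(i))\}$$
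belongs to $D$. For each $n$,
$$
\pi(S)\wedge k_n\le\bigvee_{L\le j<n}\pi[g(j)\sim z(j)]\le\Bigl[\sum_{j\ge L}w_j[z]\ge1\Bigr].
$$
Taking the join over $n$ shows that the element on the right belongs to $U$. This contradicts (7). ∎

**Proof of Theorem A(2).** With $C=\emptyset$, Propositions 3.1 and 5.1 give $T_A\ntrianglelefteq_{\mathfrak c}T_{\rm rg}$. By Fact 1, $T_A$ is strictly above $T_{\rm rg}$.

If $C=B\setminus A$ is infinite, the same propositions give a regular ultrafilter on $\mathfrak c$ that saturates $T_C$ but not $T_A$. Since $C\subseteq B$, it saturates $T_B$ by (1). Hence $T_A\ntrianglelefteq_{\mathfrak c}T_B$. The converse implication is (1). ∎

In particular, under (H) an almost disjoint family of $\mathfrak c$ sets $A$ gives $\mathfrak c$ pairwise incomparable theories $T_A$.

## 6. Arbitrary complete Boolean algebras

This section is in ZFC. Let $U$ be an ultrafilter on a complete Boolean algebra $\mathbb B$, and let $(\varphi_\alpha(x,\bar y_\alpha):\alpha<\kappa)$ be formulas in the language of $T$.

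For finite $S\subseteq\kappa$, call a family $\mathcal R\subseteq\mathcal P(S)$ *realizable* if, for some $M\models T$ and some parameters $\bar b_\alpha$,
$$\mathcal R=\Bigl\{R\subseteq S:M\models\exists x\bigwedge_{\alpha\in R}\varphi_\alpha(x,\bar b_\alpha)\Bigr\}.$$
A monotone map $f:[\kappa]^{<\omega}\to U$ is a *$T$-possibility* if, for some such sequence of formulas,
$$
\bigwedge_{R\in\mathcal R}f(R)\wedge\bigwedge_{R\in\mathcal P(S)\setminus\mathcal R}\neg f(R)=0
$$
whenever $S$ is finite and $\mathcal R\subseteq\mathcal P(S)$ contains all singletons of $S$ but is not realizable. This restates [8, Definition 3.2]. The conditions are finite Boolean equations, so homomorphisms preserve them.

The ultrafilter $U$ is *$(\kappa,\mathbb B,T)$-moral* if every $T$-possibility in $U$ has a multiplicative refinement in $U$.

The proof below combines the free addition of refinements, as in [7], with Sikorski's extension theorem. The point is that the homomorphism we build need not be onto.

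**Proof of Theorem C.** Up to renaming symbols there are at most $2^{\aleph_0}$ theories. Let $\mathbb F$ be the completion of the free product of copies of $\mathcal P(\kappa)$, one for each theory and one for each $\xi<2^\kappa$. By the $\Delta$-system lemma, $\mathbb F$ is $\kappa^+$-c.c. Hence each element depends on at most $\kappa$ factors, and $|\mathbb F|=2^\kappa$. Let $\mathbb F_\xi$ be the complete subalgebra generated by the factors indexed by theories and by ordinals below $\xi$. We construct increasing homomorphisms $h_\xi:\mathbb F_\xi\to\mathbb B$.

For each $T$ for which $U$ is not moral, fix a $T$-possibility $f_T$ in $U$ with no multiplicative refinement in $U$. Its range generates a Boolean subalgebra of size at most $\kappa$. Embed that subalgebra in the copy of $\mathcal P(\kappa)$ indexed by $T$, and let $f'_T$ be the image of $f_T$. Since the factors are independent, the inverses of these embeddings extend to a single homomorphism on the algebra their domains generate. By Sikorski's theorem it extends to $h_0:\mathbb F_0\to\mathbb B$.

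List all monotone maps $[\kappa]^{<\omega}\to\mathbb F$ in order type $2^\kappa$, each cofinally often. At limit stages, take unions and extend by Sikorski's theorem.

At stage $\xi$, suppose that the listed map $f$ takes values in $\mathbb F_\xi$, and that $h_\xi\circ f$ has a multiplicative refinement $g$ in $U$. Index the atoms of the $\xi$th factor as $(a_S:S\in[\kappa]^{<\omega})$, and put
$$x_\alpha=\bigvee_{S\ni\alpha}(a_S\wedge f(S)).$$
By monotonicity, $\bigwedge_{\alpha\in R}x_\alpha\le f(R)$ for every nonempty finite $R$.

We claim that $h_\xi$ extends by $x_\alpha\mapsto g(\{\alpha\})$. By Sikorski's criterion, it suffices to check that every relation
$$c\wedge\bigwedge_{\alpha\in R}x_\alpha\wedge\bigwedge_{\alpha\in R'}\neg x_\alpha=0$$
is preserved, where $c\in\mathbb F_\xi$ and $R,R'$ are disjoint finite sets. Meet this relation with $a_R$ and use independence. If $R=\emptyset$, we get $c=0$. Otherwise we get $c\wedge f(R)=0$, and hence $h_\xi(c)\wedge g(R)=0$. In both cases the relation is preserved.

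Extend the resulting homomorphism to $h_{\xi+1}$. If the supposition about $f$ fails, take any extension of $h_\xi$.

Since $\operatorname{cf}(2^\kappa)>\kappa$, every subset of $\mathbb F$ of size at most $\kappa$ lies in some $\mathbb F_\xi$. Put $h=\bigcup_\xi h_\xi$ and $U'=h^{-1}[U]$.

Suppose $U$ is moral for $T$, and let $f$ be a $T$-possibility in $U'$. Then $h\circ f$ is a $T$-possibility in $U$, so $f$ was treated at some stage. The map $R\mapsto f(\emptyset)\wedge\bigwedge_{\alpha\in R}x_\alpha$ is a multiplicative refinement of $f$ in $U'$.

Suppose $U$ is not moral for $T$. Then $f'_T$ is a $T$-possibility in $U'$. It has no multiplicative refinement in $U'$, since $h$ would send one to a refinement of $f_T$ in $U$.

So $U'$ and $U$ are moral for the same theories. Apply Fact 3 to $(\mathbb F,U')$. ∎

For $\kappa$-regular ultrafilters, morality is equivalent to $\kappa^+$-saturation of Boolean ultrapowers [8, Theorem 3.8]. Theorem C therefore answers Parente's question affirmatively.

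**Corollary 6.1.** *$T_0\trianglelefteq_\kappa T_1$ if and only if, on every complete Boolean algebra, every $\kappa$-regular ultrafilter that $\kappa^+$-saturates $T_1$ also $\kappa^+$-saturates $T_0$.*
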